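\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,mathtools,amssymb}
\usepackage{enumitem}
\usepackage[margin=1.10in]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\wcl}[1]{\overline{#1}^{\,\mathrm w}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\title[Factorization into multiplications and convolutions]{Exact Factorization of Unitary Operators into Multiplications and Convolutions}
\author{Claude}
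\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Multiplication operators and Fourier multipliers generate $B(L^2(\R))$ as a von Neumann algebra. We show that they generate it with no closure at all. Every unitary operator on $L^2(\R^d)$ is exactly a product of $23$ factors, alternately unimodular multiplication operators and unimodular Fourier multipliers, and a generic unitary operator is a product of $12$. The same bounds hold on every second countable locally compact abelian group that is neither compact nor discrete. On an infinite compact or discrete abelian group, the two classes do not even generate all bounded operators as a $C^*$-algebra. As consequences, every unitary operator on $L^2(\R^d)$ is the propagator of a free particle that receives $23$ equally spaced potential kicks, and the unitary group of $\ell^2$ is a product of $23$ abelian subgroups. The proof combines random phases, weak limits of short products, and Baire category.
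\end{abstract}
\maketitle

\section{Introduction}

A function in $L^2(\R)$ can be changed, without changing its norm, by altering its phase or the phase of its Fourier transform. Which unitary operators result from finitely many such changes? For the discrete Fourier transform on $\C^N$, a dimension count shows that a general unitary matrix needs at least $N$ of them. One might therefore expect that on the line most unitary operators can only be approximated. We prove that every one of them is obtained exactly, in a number of steps bounded by an absolute constant.

The factorization problem comes from Fourier optics, where the two operations are performed by phase plates and lenses \cite{SchmidEtAl,MorizurEtAl}. It has an operator-algebraic counterpart. Multiplication operators and Fourier multipliers form two maximal abelian algebras with trivial joint commutant, so the algebra they generate is strongly dense in the bounded operators. The question is whether it is norm dense, or even contains every bounded operator.

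Throughout, $G$ is an infinite second countable locally compact abelian group and $\Gamma$ is its dual. Both are written additively, and $|E|$ denotes Haar measure. We normalize the measures so that the Fourier transform $\widehat f(\gamma)=\int f(x)\overline{\gamma(x)}\,dx$ is unitary. Put $H=L^2(G)$. The unitary group $U(H)$ carries the strong operator topology, in which it is a Polish group.

\begin{definition}
For $a\in L^\infty(G)$ and $b\in L^\infty(\Gamma)$, define operators on $H$ by
\[
 a(Q)f=af,\qquad \widehat{b(P)f}=b\widehat f.
\]
These are the \emph{multipliers of type $Q$} and \emph{of type $P$}, with \emph{symbols} $a$ and $b$. A multiplier is \emph{compactly supported} if its symbol is, and it is a \emph{phase} if its symbol has modulus one. We write $\cQ$ and $\cP$ for the groups of phases of the two types. They are closed abelian subgroups of $U(H)$.
\end{definition}

\subsection{The factorization theorem}
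Both forms of the problem have the same answer, which depends only on the topology of $G$.

\begin{maintheorem}\label{thm:main}
The following conditions are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The group $G$ is neither compact nor discrete.
\item Every $U\in U(H)$ is a product of $23$ phases,
\[
 U=a_{12}(Q)\,b_{11}(P)\,a_{11}(Q)\cdots b_1(P)\,a_1(Q).
\]
\item Every bounded operator on $H$ is a finite sum of finite products of multipliers.
\item The multipliers generate $B(H)$ as a $C^*$-algebra.
\end{enumerate}
\end{maintheorem}

We know of no earlier result deciding \textup{(b)}, \textup{(c)}, or \textup{(d)} for $G=\R$, even if the number of factors in \textup{(b)} may depend on $U$. We do not claim that $23$ is optimal.

Exact factorizations are known for finite cyclic groups. Schmid, Steinwandt, M\"uller-Quade, R\"otteler, and Beth showed that every complex $N\times N$ matrix is a product of diagonal and circulant matrices \cite{SchmidEtAl}. Huhtanen and Per\"am\"aki bounded the number of factors by $2N-1$ \cite{HuhtanenPeramaki}. For unitary matrices of even size, L\'opez-Pastor, Lundeen, and Marquardt gave a factorization with $6N+1$ phases \cite{LopezPastorEtAl}; see \cite{GirouardQuesada,AlvarezBarral} for later work on the length. These lengths necessarily tend to infinity with $N$.

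In infinite dimensions, the earlier results concern finitely many vectors at a time. Morizur et al.\ showed that phase plates and Fourier transforms can approximate any unitary transformation of finitely many optical modes \cite{MorizurEtAl}. Recently Nehoran, Slote, and Yuen achieved bounded length by enlarging the space. After a reduction to real symmetric involutions, they realize a unitary matrix by three quadratic phases and two Fourier transforms acting on an encoded copy of $\C^N$ in $L^2(\R^N)$ \cite[Theorem~4.1]{NehoranSloteYuen}. There the ambient group depends on $N$, and the operator is prescribed only on the encoded subspace. In Theorem~\ref{thm:main} the group is fixed and the operator is prescribed on all of $H$.

\subsection{Generic operators}
Condition \textup{(b)} follows from a shorter factorization of generic operators, because a comeager subset of a Polish group meets each of its translates.

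\begin{maintheorem}\label{thm:generic}
If $G$ is neither compact nor discrete, then the set $(\cP\cQ)^6$ of alternating products of twelve phases is comeager in $U(H)$.
\end{maintheorem}

Ricard and Rosendal used Baire category in this way to study generation of the unitary group \cite{RicardRosendal}. The method yields measurable symbols and gives no formulas for them.

\subsection{From approximation to equality}
The basic move is easiest to see for $G=\R$. Let $T_y$ be translation by $y$, and let $M_t$ be multiplication by $e^{2\pi itx}$. Suppose that $E_1,\ldots,E_m$ partition $\R$ and that their translates $E_j+y_j$ do too. For large $t$, three phases perform
\[
 1_{E_j}f\longmapsto M_{jt}1_{E_j}f
 \longmapsto M_{jt}T_{y_j}1_{E_j}f
 \longmapsto T_{y_j}1_{E_j}f
\]
for all $j$ at once, up to a small error. The first labels the pieces by distinct frequencies, the second translates each frequency band separately, and the third removes the labels. This is a piecewise version of Bryngdahl's optical coordinate transformations \cite{Bryngdahl}.

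A random phase of type $P$ gives any finite orthonormal family an almost Gaussian distribution of values, as in the work of Salem and Zygmund on random trigonometric sums \cite{SalemZygmund}. Two families treated in this way nearly differ by a rearrangement, so five phases move one close to the other. Gaussian symmetry also underlies \cite{NehoranSloteYuen}. Successive shears that read and preserve a label were used for discrete subsets of $\C^n$ by Rosay and Rudin \cite{RosayRudin}. On homogeneous spaces, Dvorsky precedes such shears by a random element of a compact group \cite[Sections~3--4]{Dvorsky}.

Approximation alone does not give Theorem~\ref{thm:generic}, and the main work is to localize it. We confine each of twelve phases to an arbitrarily small open set and prove that their products are still somewhere dense. Weak limits of phases are arbitrary contractive multipliers, so a product can divide a vector into a weakly convergent part and a remainder that escapes to infinity. Proposition~\ref{prop:ball} shows that five factors can adjust the convergent part by any operator of small norm. Proposition~\ref{prop:transport} shows that seven factors can send the remainder to any other remainder with the same inner products. Two last factors have a compact weak limit, which turns the norm condition into a strongly open one. Adjacent blocks share a factor, giving $5+7+2-2=12$.

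\subsection{Examples and applications}
Theorem~\ref{thm:main}\textup{(b)} holds for $\R^d$, for the $p$-adic numbers, and for $\Z\times\T$. It fails for $\Z$ and for $\T$. On $\R^d$, one fixed Fourier multiplier is enough.

\begin{corollary}\label{cor:kicks}
Fix $d\ge1$ and a real number $t\ne0$. For every unitary operator $U$ on $L^2(\R^d)$, there are real measurable functions $v_0,\ldots,v_{22}$ such that
\[
 U=e^{iv_{22}}\,e^{it\Delta}\,e^{iv_{21}}\,e^{it\Delta}\cdots e^{it\Delta}\,e^{iv_0}.
\]
\end{corollary}

The second application concerns the abstract unitary group. Ab\'ert and Keleti proved that every permutation of the plane is a product of boundedly many slides \cite{AbertKeleti}, and Ab\'ert proved that every infinite symmetric group is a product of finitely many abelian subgroups \cite{Abert}. Seress reduced their number to $14$ \cite{Seress}, and Elliott and Levine to $9$ for a countable set \cite{ElliottLevine}. We obtain the Hilbert space analogue.

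\begin{corollary}\label{cor:abelian}
The unitary group of a separable infinite-dimensional Hilbert space is a product of $23$ abelian subgroups. Its algebra of bounded operators is generated, without closure, by two maximal abelian self-adjoint subalgebras.
\end{corollary}

Sections~\ref{sec:multipliers}--\ref{sec:twelve} prove Theorem~\ref{thm:generic}. Section~\ref{sec:remaining} treats compact and discrete groups and completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:euclidean} proves the corollaries.

\section{Multipliers and weak limits}\label{sec:multipliers}

Until the end of Section~\ref{sec:twelve}, the group $G$ is neither compact nor discrete. The same is then true of $\Gamma$, and both Haar measures are nonatomic. The Fourier transform exchanges the two types of multipliers. Hence a statement proved for all such groups also holds with the types exchanged.

For $x\in G$ and $\gamma\in\Gamma$, put $T_xf=f(\cdot-x)$ and $M_\gamma f=\gamma f$. Then $M_\gamma\in\cQ$, and $T_x\in\cP$ has symbol $\gamma\mapsto\overline{\gamma(x)}$. These two operators commute up to a scalar, and
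\begin{equation}\label{eq:covariance}
 T_xa(Q)T_x^*=a(Q-x),\qquad M_\gamma b(P)M_\gamma^*=b(P-\gamma).
\end{equation}
Fix increasing compact exhaustions $K_R$ of $G$ and $L_R$ of $\Gamma$. We write $\chi_R^Q=1_{K_R}(Q)$ and $\chi_R^P=1_{L_R}(P)$, or simply $\chi_R$ when the type is that of the adjacent multiplier.

\subsection{Neighborhoods of a phase}
Let $\wcl S$ denote closure in the weak operator topology. This topology is metrizable on bounded sets and agrees with the strong topology on $U(H)$. Multiplication is separately weakly continuous, so
\begin{equation}\label{eq:weakproduct}
 \wcl{S_k}\cdots\wcl{S_1}\subseteq\wcl{S_k\cdots S_1}.
\end{equation}

\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item A product of two compactly supported multipliers of opposite types is a compact operator.
\item Let $O$ be a neighborhood of a phase $c$ in its group $\cQ$ or $\cP$. For all large $R$ and all small $\delta>0$, every multiplier $e$ of the same type with
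\[
 \|e\|\le1,\qquad \|\chi_R(e-c)\|\le\delta
\]
belongs to $\wcl O$. If such an $e$ is a phase, it belongs to $O$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operator $a(Q)b(P)$ has kernel $a(x)\check b(x-y)$, where $\check b$ is the inverse Fourier transform of $b$. This kernel is square integrable when $a$ and $b$ are bounded and compactly supported. Taking adjoints handles the other order and proves \textup{(a)}.

For \textup{(b)}, we first note that every contractive multiplier is a weak limit of phases of its type. Write its symbol as $(u+v)/2$ with $u,v$ measurable and unimodular. Since Haar measure is nonatomic and $\sigma$-finite, there are sets $E_k$ with $1_{E_k}\to1/2$ weak-$*$. The unimodular symbols $u1_{E_k}+v(1-1_{E_k})$ have the required limit.

The neighborhood $O$ contains all phases of the given type in some weakly open set
\[
 \{e:|\langle(e-c)f_j,g_j\rangle|<\eta\text{ for }1\le j\le m\}.
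\]
For $e$ as in the statement, $\|(e-c)f_j\|\le\delta\|f_j\|+2\|(1-\chi_R)f_j\|$. Thus $e$ lies in this open set when $R$ is large and $\delta$ is small. Phases converging weakly to $e$ eventually lie in it as well.
\end{proof}

\subsection{Almost central cutoffs}

\begin{lemma}\label{lem:cutoff}
There are real functions $\varphi_r\in C_c(G)$, with $|\varphi_r|\le1$, that tend to one uniformly on compact sets and satisfy
\[
 \|[\varphi_r(Q),b(P)]\|\longrightarrow0
\]
for every bounded uniformly continuous function $b$ on $\Gamma$.
\end{lemma}
\begin{proof}
Let $N_r$ be a decreasing base of compact symmetric neighborhoods of $0$ in $\Gamma$. The inverse Fourier transform of $|N_r|^{-1/2}1_{N_r}$ is a real unit vector. Choose a real unit vector $g_r\in C_c(G)$ within $1/r$ of it. The probability measures $d\nu_r=|\widehat g_r|^2d\gamma$ satisfy $\nu_r(N_r)\to1$. Set
\[
 \varphi_r(x)=\int_G g_r(x+y)g_r(y)\,dy=\int_\Gamma\gamma(x)\,d\nu_r(\gamma).
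\]
The first expression shows that $\varphi_r$ is real and belongs to $C_c(G)$. The second shows that $|\varphi_r|\le1$ and that $\varphi_r\to1$ uniformly on compact sets. Since $\varphi_r(Q)=\int M_\gamma\,d\nu_r(\gamma)$, formula \eqref{eq:covariance} gives
\[
 \|[\varphi_r(Q),b(P)]\|\le\int_\Gamma\|b(\cdot-\gamma)-b\|_\infty\,d\nu_r(\gamma)\longrightarrow0.\qedhere
\]
\end{proof}

\subsection{Displacing a product}
We can move the intermediate stages of a product to infinity without changing the product. Fix sequences $x_t\in G$ and $\gamma_t\in\Gamma$ that leave every compact set. Given multipliers $d_1,\ldots,d_5$ of alternating types, let $D_1$ be whichever of $T_{x_t},M_{\gamma_t}$ has the type of $d_1$, and let $D_2$ be the other. Put
\[
 V_0=V_5=I,\qquad V_1=V_4=D_1,\qquad V_2=V_3=D_2D_1,
\]
suppressing the dependence on $t$, and define
\[
 d_i^{\,t}=V_i\,d_i\,V_{i-1}^*\qquad(1\le i\le5).
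\]

\begin{lemma}\label{lem:displace}
Each $d_i^{\,t}$ is a multiplier with the same type and norm as $d_i$, and it is a phase if $d_i$ is. Moreover,
\begin{equation}\label{eq:partial}
 d_i^{\,t}\cdots d_1^{\,t}=V_i\,d_i\cdots d_1\qquad(1\le i\le5).
\end{equation}
As $t\to\infty$, the operators $V_4$ and $V_4^*$ tend weakly to zero. If $i\in\{2,3,4\}$ and $e$ is a compactly supported multiplier of the type of $d_i$, then $eV_{i-1}$ and $eV_{i-1}^*$ tend strongly to zero.
\end{lemma}
\begin{proof}
By symmetry, suppose that $d_1$ has type $P$. Write $T=T_{x_t}$ and $M=M_{\gamma_t}$. The five displaced factors are
\[
 Td_1,\qquad M(Td_2T^*),\qquad Md_3M^*,\qquad (Td_4T^*)M^*,\qquad d_5T^*.
\]
Their types follow from \eqref{eq:covariance}, and \eqref{eq:partial} follows by cancellation. Translates of a fixed vector by $\pm x_t$ tend weakly to zero.

For $i=2,4$, the functions $|V_{i-1}f|$ and $|V_{i-1}^*f|$ are translates of $|f|$ by $\pm x_t$. For $i=3$, the moduli of the Fourier transforms of $V_2f$ and $V_2^*f$ are translates of $|\widehat f|$ by $\pm\gamma_t$. In each case the mass on a fixed compact set tends to zero.
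\end{proof}

\section{Moving finitely many vectors}\label{sec:finite}

This section supplies the approximation used twice in Section~\ref{sec:weak}.

\begin{proposition}\label{prop:dense}
The sets $\cP\cQ\cP\cQ\cP$ and $\cQ\cP\cQ\cP\cQ$ are dense in $U(H)$.
\end{proposition}

The three middle factors approximate a rearrangement of $G$, and the outer factors are chosen at random.

\subsection{Piecewise translations}
A bijection $\theta:G\to G$ is a \emph{piecewise translation} if there is a finite measurable partition $G=E_1\sqcup\cdots\sqcup E_m$ such that $\theta(x)=x+y_j$ on $E_j$. It defines the unitary operator $U_\theta f=f\circ\theta^{-1}=\sum_jT_{y_j}(1_{E_j}f)$.

\begin{lemma}\label{lem:piecewise}
For every piecewise translation $\theta$, the operator $U_\theta$ lies in the closure of $\cQ\cP\cQ$.
\end{lemma}
\begin{proof}
Given $R$, use noncompactness of $\Gamma$ to choose $\beta_1,\ldots,\beta_m$ with the sets $\beta_j+L_R$ disjoint. Let $a$ equal the character $\beta_j$ on $E_j$, and let $a'$ equal $\overline{\beta_j}$ on $E_j+y_j$. Put $b(\beta_j+\gamma)=\overline{\gamma(y_j)}$ for $\gamma\in L_R$, and $b=1$ elsewhere.

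For $f_j=1_{E_j}f$, we have $b(P)a(Q)f_j=M_{\beta_j}b(P+\beta_j)f_j$. This vector is within $2\|(1-\chi_R^P)f_j\|$ of $M_{\beta_j}T_{y_j}f_j$, which $a'(Q)$ sends to $T_{y_j}f_j$. Therefore
\[
 \|a'(Q)b(P)a(Q)f-U_\theta f\|\le2\sum_j\|(1-\chi_R^P)f_j\|,
\]
and the right side tends to zero as $R\to\infty$.
\end{proof}

We also need a standard fact about Haar measure.

\begin{lemma}\label{lem:congruent}
Let $A_1,\ldots,A_N\subset\Gamma$ have the same finite positive measure. There are countably many measurable sets $C_j$ and elements $\gamma_{jk}\in\Gamma$ such that, for each $k$, the sets $\gamma_{jk}+C_j$ partition $A_k$ up to a null set.
\end{lemma}
\begin{proof}
The identity $\int|A\cap(A'-\gamma)|\,d\gamma=|A||A'|$, applied repeatedly, shows that any finitely many sets of positive measure contain translates of one set of positive measure. Take a maximal family of sets $C_j$ of positive measure, together with translates $\gamma_{jk}+C_j\subset A_k$ that are disjoint for each fixed $k$. This family is countable. The uncovered parts of the $A_k$ have equal measure, and maximality forces that measure to be zero.
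\end{proof}

\subsection{Random phases}
Let $\mathsf W$ be the quadratic Wasserstein distance between probability measures on $\C^n$. It metrizes weak convergence together with convergence of second moments \cite[Theorem~6.9]{Villani}. For the empirical measures of $z_1,\ldots,z_m$ and $z_1',\ldots,z_m'$, Birkhoff's theorem on doubly stochastic matrices identifies $\mathsf W^2$ with
\[
 \min_{\pi\in S_m}\frac1m\sum_{l=1}^m|z_l-z'_{\pi(l)}|^2.
\]

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Regard two orthonormal $n$-tuples in $H$ as functions $\xi,\xi'\in L^2(G;\C^n)$, on which operators act componentwise, and let $\eps>0$. By Lemma~\ref{lem:piecewise} and the symmetry between the types, it suffices to find unimodular symbols $b,b'$ and a piecewise translation $\theta$ with
\begin{equation}\label{eq:goal}
 \|U_\theta b(P)\xi-b'(P)\xi'\|<4\eps.
\end{equation}
By approximation and Gram--Schmidt orthogonalization, we may assume that $\widehat\xi$ and $\widehat{\xi'}$ are simple functions.

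For small $\tau>0$, cut each nonzero level set of $\widehat\xi$ into sets of measure $\tau$, discarding a remainder of smaller measure. This approximates $\widehat\xi$ by
\[
 \tau^{-1/2}\sum_kv_k1_{A_k},\qquad |A_k|=\tau,\quad v_k\in\C^n.
\]
As $\tau\to0$, the error tends to zero, $\max_k|v_k|\to0$, and $\sum_kv_kv_k^*\to I$. Let $\lambda$ be the law of $\sum_k\omega_kv_k$, where the $\omega_k$ are independent and uniform on the unit circle. By Lindeberg's theorem, $\lambda$ tends weakly to the standard complex Gaussian law, and its second moment tends to $n$. Define $A_k',v_k',\lambda'$ from $\xi'$ in the same way. Fix $\tau$ so small that both approximation errors and $\mathsf W(\lambda,\lambda')$ are less than $\eps$.

The laws $\lambda$ and $\lambda'$ have compact support. The law of large numbers and bounded convergence therefore give an $m$ such that independent samples $z_l$ from $\lambda$ and $z_l'$ from $\lambda'$ satisfy
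\begin{equation}\label{eq:matching}
 \mathbb E\min_{\pi\in S_m}\sum_{l=1}^m|z_l-z'_{\pi(l)}|^2<m\eps^2.
\end{equation}
Divide each $A_k$ and each $A_k'$ into $m$ sets of equal measure, indexed by $l$, and apply Lemma~\ref{lem:congruent} to all these sets. The $l$th part of $A_k$ is partitioned by sets $\gamma_{jkl}+C_j$, and the $l$th part of $A_k'$ by sets $\gamma'_{jkl}+C_j$. Let $w_j$ be the inverse Fourier transform of $\tau^{-1/2}1_{C_j}$. Keep only finitely many indices $j$, but enough that
\[
 \xi_0(x)=\sum_{j,k,l}\gamma_{jkl}(x)w_j(x)v_k,\qquad
 \xi_0'(x)=\sum_{j,k,l}\gamma'_{jkl}(x)w_j(x)v_k'
\]
satisfy $\|\xi-\xi_0\|<\eps$ and $\|\xi'-\xi_0'\|<\eps$. Note that $\sum_j\|w_j\|^2\le1/m$.

Take $\omega_{kl}$ and $\omega'_{kl}$ independent and uniform on the unit circle, and put
\[
 f_{jl}(x)=w_j(x)\sum_k\omega_{kl}\gamma_{jkl}(x)v_k,\qquad
 f'_{jl}(x)=w_j(x)\sum_k\omega'_{kl}\gamma'_{jkl}(x)v_k'.
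\]
For fixed $j$ and $x$, the sums over $k$ are independent samples from $\lambda$ and $\lambda'$, indexed by $l$. By \eqref{eq:matching} and Fubini's theorem, some choice of the $\omega_{kl},\omega'_{kl}$ gives
\begin{equation}\label{eq:cost}
 \sum_j\int_G\min_{\pi\in S_m}\sum_l|f_{jl}(x)-f'_{j\pi(l)}(x)|^2\,dx<\eps^2.
\end{equation}
Fix this choice. Let $\pi_{j,x}$ be the first minimizing permutation in a fixed ordering of $S_m$; it depends measurably on $x$.

Choose a compact set $E\subset G$ with
\[
 \sum_{j,l}\bigl(\|1_{G\setminus E}f_{jl}\|+\|1_{G\setminus E}f'_{jl}\|\bigr)<\eps,
\]
and then points $y_{jl}$ with the sets $y_{jl}+E$ disjoint. Define $b(\gamma)=\omega_{kl}\overline{\gamma(y_{jl})}$ on $\gamma_{jkl}+C_j$, and $b=1$ elsewhere. Define $b'$ from the primed data and the same points $y_{jl}$. Then
\[
 b(P)\xi_0=\sum_{j,l}T_{y_{jl}}f_{jl},\qquad
 b'(P)\xi_0'=\sum_{j,l}T_{y_{jl}}f'_{jl}.
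\]
Let $\theta$ send $y_{jl}+x$ to $y_{j\pi_{j,x}(l)}+x$ for $x\in E$, and fix all other points. This is a piecewise translation. If $f_{jl}$ and $f'_{jl}$ are restricted to $E$, the squared distance between $U_\theta$ of the first sum and the second sum is at most the left side of \eqref{eq:cost}. Hence $\|U_\theta b(P)\xi_0-b'(P)\xi_0'\|<2\eps$, which proves \eqref{eq:goal}.
\end{proof}

\section{Products with constrained factors}\label{sec:weak}

We now restrict the factors to small sets. The first result adjusts the weak limit of a product. The second moves the part of a vector that the weak limit does not see. Both apply Lemma~\ref{lem:displace} to a product furnished by Proposition~\ref{prop:dense}.

\subsection{A ball of weak limits}

\begin{proposition}\label{prop:ball}
Let $g_1,\ldots,g_5$ be compactly supported multipliers of alternating types, and let $\delta>0$. Every operator $X$ with $\|X-g_5\cdots g_1\|\le\delta^5$ is a weak limit of products
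\[
 (g_5+e_5)\cdots(g_1+e_1),
\]
where $e_i$ is a multiplier of the type of $g_i$ and $\|e_i\|\le\delta$.
\end{proposition}
\begin{proof}
The unitary operators are weakly dense in the unit ball of $B(H)$ \cite{Halmos}. Apply Proposition~\ref{prop:dense} and truncate the symbols. This shows that the products $d_5\cdots d_1$ of compactly supported contractive multipliers, with $d_i$ of the type of $g_i$, are weakly dense in that ball. We may therefore assume that
\[
 X=g_5\cdots g_1+\delta^5d_5\cdots d_1.
\]

Take $e_i=\delta d_i^{\,t}$ and fix $f\in H$. We claim that, for $1\le i\le4$,
\begin{equation}\label{eq:twopaths}
 (g_i+e_i)\cdots(g_1+e_1)f=g_i\cdots g_1f+\delta^iV_id_i\cdots d_1f+o(1)
\end{equation}
in norm as $t\to\infty$. The case $i=1$ is an identity. Applying $g_i+\delta V_id_iV_{i-1}^*$ to the formula for $i-1$ gives the two terms in \eqref{eq:twopaths} and the cross terms
\[
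 \delta^{i-1}(g_iV_{i-1})\,d_{i-1}\cdots d_1f,\qquad
 \delta V_i\,(d_iV_{i-1}^*)\,g_{i-1}\cdots g_1f.
\]
For $i=2,3,4$, these tend to zero in norm by Lemma~\ref{lem:displace}. This proves the claim. For $i=5$, they tend weakly to zero, because $V_5=I$ and $V_4,V_4^*\to0$ weakly. The full product thus tends weakly to $X$.
\end{proof}

\subsection{Matching weakly convergent families}
For a linear map $\rho:\C^n\to H$, we use the operator norm and write $|\rho|=(\rho^*\rho)^{1/2}$. Weak convergence of such maps means weak convergence of their columns.

\begin{proposition}\label{prop:transport}
Let $c_1,\ldots,c_7$ be phases of alternating types, with $c_1\in\cQ$, and let $O_i$ be a neighborhood of $c_i$ in its group. Put $W=c_7\cdots c_1$. Suppose that isometries $X_k,Y_k:\C^n\to H$ converge weakly to $X$ and $WX$, respectively. Then
\[
 \inf\{\|SX_k-Y_k\|:k\ge1,\ S\in O_7\cdots O_1\}=0.
\]
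\end{proposition}
\begin{proof}
Fix $\eps>0$. Let $p_i$ be the projection $\chi_R$ of the type of $c_i$. By Lemma~\ref{lem:basic}\textup{(b)}, we can choose $R$ so large that every phase $c_i'$ of that type with
\begin{equation}\label{eq:allowed}
 p_ic_i'=p_ic_i
\end{equation}
belongs to $O_i$, and also $\sum_i\|(1-p_i)c_{i-1}\cdots c_1X\|<\eps$. The telescoping identity
\begin{equation}\label{eq:telescope}
 c_7'\cdots c_1'-c_7\cdots c_1=\sum_ic_7'\cdots c_{i+1}'(c_i'-c_i)c_{i-1}\cdots c_1
\end{equation}
shows that all phases satisfying \eqref{eq:allowed} have
\begin{equation}\label{eq:core}
 \|c_7'\cdots c_1'X-WX\|<2\eps.
\end{equation}
We use the remaining freedom to match the remainders $\rho_k=X_k-X$ and $\sigma_k=Y_k-WX$.

These remainders tend weakly to zero. Since $X_k$ and $Y_k$ are isometries, the matrices $\rho_k^*\rho_k$ and $\sigma_k^*\sigma_k$ both tend to $I-X^*X$. Write $q=\chi_R^Q$ and $p=\chi_R^P$. The operators $pc_1q$ and $pc_7^*q$ are compact by Lemma~\ref{lem:basic}\textup{(a)}. We can therefore fix $k$ with
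\[
 \|pc_1q\rho_k\|<\eps,\qquad \|pc_7^*q\sigma_k\|<\eps,\qquad
 \bigl\||\rho_k|-|\sigma_k|\bigr\|<\eps.
\]
Define the two outer phases by
\[
 c_1'=c_1q+M_\gamma(1-q),\qquad c_7'=c_7q+M_\gamma^*(1-q),
\]
and put $\rho=c_1'\rho_k$ and $\sigma=(c_7')^*\sigma_k$. As $\gamma$ leaves every compact set, $pM_\gamma$ tends strongly to zero. Hence $\gamma$ can be chosen so that
\begin{equation}\label{eq:highfrequency}
 \|p\rho\|<\eps,\qquad \|p\sigma\|<\eps.
\end{equation}

There are polar decompositions $\rho=J|\rho_k|$ and $\sigma=J'|\sigma_k|$ with isometries $J,J':\C^n\to H$. A unitary operator carrying $J$ to $J'$ sends $\rho$ to within $\eps$ of $\sigma$. Proposition~\ref{prop:dense} gives a product of phases $D=d_5\cdots d_1\in\cP\cQ\cP\cQ\cP$ with
\begin{equation}\label{eq:D}
 \|D\rho-\sigma\|<\eps.
\end{equation}
Displace this product and define the five inner phases by
\[
 c_{i+1}'=c_{i+1}p_{i+1}+d_i^{\,t}(1-p_{i+1})\qquad(1\le i\le5).
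\]
Telescoping as in \eqref{eq:telescope} and using \eqref{eq:partial}, we obtain
\[
 \|c_6'\cdots c_2'\rho-D\rho\|\le2\sum_{i=1}^5\|p_{i+1}V_{i-1}d_{i-1}\cdots d_1\rho\|.
\]
The term $i=1$ is $\|p\rho\|<\eps$. The terms $i=2,3,4$ tend to zero by Lemma~\ref{lem:displace}. Since $V_4$ and $d_5$ are phases of type $P$, the term $i=5$ equals $\|pD\rho\|$, which is less than $2\eps$ by \eqref{eq:highfrequency} and \eqref{eq:D}. For large $t$, it follows that $\|c_6'\cdots c_2'\rho-\sigma\|<7\eps$.

All seven phases satisfy \eqref{eq:allowed}, so $S=c_7'\cdots c_1'$ belongs to $O_7\cdots O_1$. We have shown that $\|S\rho_k-\sigma_k\|<7\eps$. Adding \eqref{eq:core} gives $\|SX_k-Y_k\|<9\eps$.
\end{proof}

\section{Products of twelve phases}\label{sec:twelve}

In this section, odd indices have type $Q$ and even indices have type $P$. We combine the two preceding propositions and then apply Baire's theorem.

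\subsection{Local density}

\begin{proposition}\label{prop:local}
Let $O_1,\ldots,O_{12}$ be nonempty open subsets of $\cQ$ and $\cP$, alternately. The closure of $O_{12}\cdots O_1$ in $U(H)$ has nonempty interior.
\end{proposition}
\begin{proof}
Phases with symbols $e^{ih}$, where $h$ is real, continuous, and compactly supported, are dense in each group. We can therefore choose $c_i\in O_i$ with uniformly continuous symbols. Put
\[
 W=c_{12}\cdots c_1,\qquad W_0=c_{10}\cdots c_6.
\]
Choose neighborhoods $O_i'\subseteq O_i$ of $c_i$, and a neighborhood $N$ of $I$ in $\cQ$, such that
\begin{equation}\label{eq:merge}
 NO_5'\subseteq O_5,\qquad O_{11}'N\subseteq O_{11}.
\end{equation}
Lemma~\ref{lem:basic}\textup{(b)} gives $R$ and $\delta\in(0,1)$ such that, for every $i$ and every contractive multiplier $e$ of the type of $c_i$,
\begin{equation}\label{eq:room}
 \|\chi_R(e-c_i)\|\le7\delta\quad\Longrightarrow\quad e\in\wcl{O_i'}.
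\end{equation}

Let $\Phi=\varphi(Q)$ and $\Psi=\psi(P)$ be cutoffs from Lemma~\ref{lem:cutoff} and its dual, with symbols within $\delta$ of one on $K_R$ and $L_R$. Define
\[
 g_i=(1-\delta)c_i\Phi\quad(i=1,3,5),\qquad
 g_i=(1-\delta)c_i\Psi\quad(i=2,4),
\]
and
\[
 C=g_5\cdots g_1,\qquad Z=\bigl((1-\delta)^5c_{12}\Psi^2\bigr)\bigl(c_{11}\Phi^3\bigr).
\]
If the self-adjoint operators $\Phi$ and $\Psi$ commuted with each other and with all $c_i$, then both $C$ and $W_0^*Z^*W$ would equal $(1-\delta)^5c_5\cdots c_1\Phi^3\Psi^2$. The norm of their difference is therefore at most an absolute constant times the largest norm of these commutators. Choose $\Psi$ to commute sufficiently well with the $c_i$. Then choose $\Phi$ to commute sufficiently well with the $c_i$ and with $\Psi$. In this way we arrange that $W$ belongs to
\[
 \mathcal V=\{U\in U(H):\|W_0^*Z^*U-C\|<\delta^5\}.
\]
The operator $Z$ is compact by Lemma~\ref{lem:basic}\textup{(a)}. Inversion is strongly continuous on $U(H)$, so $U\mapsto Z^*U=(U^*Z)^*$ is continuous into the norm topology. Thus $\mathcal V$ is a nonempty open subset of $U(H)$. We show that it lies in the closure of $O_{12}\cdots O_1$.

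Let $U\in\mathcal V$ and put $X=W_0^*Z^*U$. If $e_i$ is a multiplier of the type of $g_i$ with $\|e_i\|\le\delta$, then
\[
 \|g_i+e_i\|\le1,\qquad \|\chi_R(g_i+e_i-c_i)\|\le3\delta.
\]
By \eqref{eq:room}, \eqref{eq:weakproduct}, and Proposition~\ref{prop:ball}, there is a sequence
\[
 S_k\in O_5'\cdots O_1',\qquad S_k\longrightarrow X\quad\text{weakly}.
\]
The two displayed factors of $Z$ also satisfy the hypothesis of \eqref{eq:room}, with errors at most $7\delta$ and $3\delta$. Hence there is a sequence
\[
 S_k'\in O_{12}'O_{11}',\qquad S_k'\longrightarrow Z\quad\text{weakly}.
\]

Fix an isometry $J:\C^n\to H$ and $\eps>0$. The isometries
\[
 X_k=S_kJ,\qquad Y_k=(S_k')^*UJ
\]
converge weakly to $XJ$ and $Z^*UJ=W_0XJ$. Apply Proposition~\ref{prop:transport} to the seven phases $I,c_6,\ldots,c_{10},I$, with neighborhoods $N,O_6,\ldots,O_{10},N$. It gives $k$ and $S\in NO_{10}\cdots O_6N$ such that
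\[
 \|S_k'SS_kJ-UJ\|=\|SX_k-Y_k\|<\eps.
\]
By \eqref{eq:merge}, the operator $S_k'SS_k$ belongs to $O_{12}\cdots O_1$. Since $J$ and $\eps$ were arbitrary, $U$ lies in the closure of this set.
\end{proof}

\subsection{The category argument}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
The map
\[
 \mu:(\cQ\times\cP)^6\longrightarrow U(H),\qquad \mu(c_1,\ldots,c_{12})=c_{12}\cdots c_1,
\]
is a continuous map of Polish spaces. Its image $\Sigma=(\cP\cQ)^6$ is analytic and so has the Baire property \cite[Theorem~21.6]{Kechris}. If $\Sigma$ were not comeager, there would be a nonempty open set $\mathcal O\subset U(H)$ and closed nowhere dense sets $F_k$ with
\[
 \Sigma\cap\mathcal O\subseteq\bigcup_kF_k.
\]
The open set $\mu^{-1}(\mathcal O)$ is nonempty by Proposition~\ref{prop:dense}, and it is covered by the closed sets $\mu^{-1}(F_k)$. By Baire's theorem, one of these contains a nonempty open box $O_1\times\cdots\times O_{12}$. Then $O_{12}\cdots O_1\subseteq F_k$ is nowhere dense, contrary to Proposition~\ref{prop:local}.
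\end{proof}

\section{The remaining groups}\label{sec:remaining}

On a discrete group, a product of multipliers keeps each basis vector near its original position, uniformly over the basis. This property survives norm limits.

\begin{proposition}\label{prop:discrete}
If $G$ is infinite and either compact or discrete, the $C^*$-algebra generated by the multipliers is a proper subalgebra of $B(H)$.
\end{proposition}
\begin{proof}
By the Fourier transform, we may assume that $G$ is discrete, with counting measure and standard basis $(\delta_x)$. Let $\mathcal L$ consist of the bounded operators $A$ with the following property: for every $\eps>0$, there is a finite set $F\subset G$ such that
\begin{equation}\label{eq:columns}
 \|1_{G\setminus(x+F)}A\delta_x\|\le\eps\qquad(x\in G).
\end{equation}
This is a norm-closed subspace containing $I$, and $a(Q)\mathcal L\subseteq\mathcal L$ for every bounded $a$.

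Let $A\in\mathcal L$ and $b(P)$ be contractions, and choose a nonempty $F$ as in \eqref{eq:columns}. There is a finite set $F'$ outside which $b(P)\delta_0$ has norm at most $\eps/|F|$. The vector $1_{x+F}A\delta_x$ is a combination of the $\delta_{x+y}$, $y\in F$, with coefficients of modulus at most one. Since $b(P)$ commutes with translations,
\[
 \|1_{G\setminus(x+F+F')}b(P)A\delta_x\|\le2\eps\qquad(x\in G).
\]
Thus $b(P)\mathcal L\subseteq\mathcal L$, and $\mathcal L$ contains the $C^*$-algebra generated by the multipliers.

Since $G$ is infinite, it contains disjoint pairs $\{x_j,y_j\}$, $j\ge1$, with distinct differences $y_j-x_j$. The permutation operator that exchanges the members of every pair violates \eqref{eq:columns} for $\eps<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume \textup{(a)} and let $U\in U(H)$. By Theorem~\ref{thm:generic}, both $\Sigma=(\cP\cQ)^6$ and $\Sigma U$ are comeager, so they intersect. Hence $c_{12}\cdots c_1U=c_{12}'\cdots c_1'$ for suitable phases, and
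\[
 U=c_1^*\cdots c_{11}^*\,(c_{12}^*c_{12}')\,c_{11}'\cdots c_1'.
\]
The expression in parentheses is a single phase of type $P$. This is an alternating product of $23$ phases that begins and ends with type $Q$, which proves \textup{(b)}.

Every bounded operator is a linear combination of four unitary operators, so \textup{(b)} implies \textup{(c)}. Condition \textup{(c)} implies \textup{(d)}, and Proposition~\ref{prop:discrete} shows that \textup{(d)} implies \textup{(a)}.
\end{proof}

\section{Free propagation and abelian subgroups}\label{sec:euclidean}

Both corollaries use only the Euclidean case of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:kicks}]
Take $G=\R^d$ and define
\[
 a(x)=e^{i|x|^2/4t},\qquad
 Ff(x)=(4\pi|t|)^{-d/2}\int_{\R^d}e^{-ix\cdot y/2t}f(y)\,dy.
\]
The operator $F$ is a rescaled Fourier transform. It is unitary and satisfies $F\cQ F^{-1}=\cP$ and $F\cP F^{-1}=\cQ$. Expanding the square in the kernel $(4\pi it)^{-d/2}e^{i|x-y|^2/4t}$ gives $e^{it\Delta}=\kappa\,a(Q)Fa(Q)$, where $|\kappa|=1$. Consequently
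\[
 \cQ\,(e^{it\Delta}\cQ)^{22}=\cQ\,(F\cQ)^{22}=\cQ\,(\cP\cQ)^{11}F^{22}.
\]
By Theorem~\ref{thm:main}\textup{(b)}, the last set is $U(H)F^{22}=U(H)$. Every unimodular measurable function has the form $e^{iv}$ with $v$ real and measurable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:abelian}]
Identify the Hilbert space with $L^2(\R)$. The groups $\cQ$ and $\cP$ are abelian, and the multipliers of each type form a maximal abelian self-adjoint subalgebra. The two assertions are Theorem~\ref{thm:main}\textup{(b)} and \textup{(c)}.
\end{proof}

\end{document}
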